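\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\fM}{\mathfrak M}
\newcommand{\ep}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\git}{/\!\!/}
\title[Moduli of cscK manifolds with automorphisms]{Ampleness of the CM line bundle\\ and moduli of constant scalar curvature\\ K\"ahler manifolds with automorphisms}
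\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Let $(X,L)$ be a polarized algebraic manifold such that $c_1(L)$ contains a K\"ahler metric of constant scalar curvature, or briefly a {\it cscK manifold}. If $\operatorname{Aut}(X,L)$ is finite, then $(X,L)$ is asymptotically Chow-stable by Donaldson \cite{Don}. For groups of positive dimension, Mabuchi \cite{M1} found an obstruction to asymptotic Chow-semistability, and proved in \cite{M2} that it is the only one. This obstruction can be nonzero even for K\"ahler--Einstein manifolds \cite{OSY}. Hence Chow quotients of high level cannot serve as moduli spaces of cscK manifolds.

We shall show that the moduli space nevertheless exists as a quasi-projective scheme, and that the CM line bundle is ample on it. No assumption is made on the automorphism groups or on the obstruction.

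As a complex analytic space, the moduli space was constructed by Fujiki--Schumacher \cite{FS} for discrete automorphism groups, and by Dervan--Naumann \cite{DN} in general. Quasi-projectivity is known for manifolds with semiample canonical bundle \cite{Vi} and for K\"ahler--Einstein Fano manifolds \cite{LWX}, \cite{XZ}. It fails for general polarized manifolds \cite{K1}. For arbitrary polarizations, even Zariski openness of stability is listed as an open problem in \cite[\S7]{BJ}. The closest algebraic results concern finite automorphism groups: Dervan \cite{Der}, using \cite{Tr}, showed that the cscK condition is very general, and Zhang--Zhou \cite{ZZ} obtained an algebraic space for certain cscK surfaces.

\section{Statement of results}

We fix a polynomial $P$ of degree $n\geq1$, and consider connected polarized manifolds with $\chi(X,L^m)=P(m)$. By Matsusaka's theorem there is $\nu$ such that $L^\nu$ is always very ample without higher cohomology. Put $p=P(\nu)-1$. Let $H$ be the scheme parametrizing pairs $(X,L)$ together with an embedding $X\subset\PP^p$ by a basis of $H^0(X,L^\nu)$. It is finite and \'etale over an open subscheme of the Hilbert scheme. The group $G=\operatorname{PGL}(p+1)$ acts on $H$, the isotropy group $G_x$ is $\operatorname{Aut}(X,L)$, and $[H/G]$ is the moduli stack.

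For $x\in H$, let $X_x\subset\PP^p$ be the corresponding manifold and $\omega_x$ its Fubini--Study form. The degree $V$ and the average scalar curvature $\bar S$ depend only on $P$ and $\nu$. In terms of Deligne pairings, the CM line bundle is, up to a positive factor,
$$
\lambda=\frac1V\Big\{\langle K,\cO(1),\dots,\cO(1)\rangle+\frac{\bar S}{n+1}\langle\cO(1),\dots,\cO(1)\rangle\Big\},
$$
where $K$ is the relative canonical bundle \cite{PRS}. Put
$$
U:=\{\,x\in H\;;\;\text{the closure of $Gx$ in $H$ contains a cscK point}\,\}.
$$

\begin{thmA}
The set $U$ is Zariski open, and $[U/G]$ has a good moduli space $\fM$ in the sense of \cite{Al}. The space $\fM$ is a quasi-projective scheme whose points are the isomorphism classes of cscK manifolds with Hilbert polynomial $P$. A positive multiple of $\lambda$ descends to an ample line bundle on $\fM$.
\end{thmA}

Thus $\fM$ is the GIT quotient of $U$ for the CM linearization, and the polystable points are exactly the cscK ones. Theorem A rests on two further results, for which we need some terminology.

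Let $Y$ be a quasi-projective variety, possibly reducible. A real function on $Y$ is a {\it model function\/} if its pull-back by some proper surjection $Y'\to Y$ equals $-\log|s_D|^2$ up to a bounded function. Here $D$ is a $\mathbb Q$-Cartier divisor supported on the boundary of a projective compactification of $Y'$. Using a compactification of $Y$ with Cartier boundary, we fix a continuous proper model function $\rho_Y\geq1$ with $e^{\rho_Y}$ semialgebraic. We also realize $Y$ as a closed real algebraic subset of a Euclidean space. A continuous function $f$ on $Y$ is called {\it tame\/} if $|f|\leq C\rho_Y$ and if, for each $\ep>0$, there is $N$ such that
$$
|f(y)-f(y')|\leq\ep\rho_Y(y)\qquad\text{whenever }\ |y-y'|\leq e^{-N\rho_Y(y)}.
$$

Choose $k>0$ such that $k\lambda$ is a $G$-linearized line bundle. The groups $G_x$ have a bounded number of components. Hence, after enlarging $k$, the group $G_x$ acts trivially on the fibre of $k\lambda$ whenever its identity component does. Let $\hat H$ be the complement of the zero section of $k\lambda$, and $\hat U$ its part over $U$. A K\"ahler form $\alpha\in c_1(\cO(1))$ on $X_x$ defines a Deligne metric $\|\cdot\|_\alpha$ on the fibre of $k\lambda$. Put
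$$
\cM(x,\alpha):=-k^{-1}\log\|x\|_\alpha^2,\qquad\varphi(x):=\inf_\alpha\cM(x,\alpha),\qquad x\in\hat H.
$$
For fixed $x$, the function $\cM$ is the K-energy plus a constant \cite{PRS}. It is invariant under the action $g(x,\alpha)=(gx,g_*\alpha)$. Write $E(x,\alpha)$ for Aubin's functional $I-J$ of $\alpha$ relative to $\omega_x$.

\begin{thmB}
The set $U$ is Zariski open, and there are constants $\delta,C>0$ such that, for all $x\in\hat U$ and all $\alpha$,
$$
\cM(x,\alpha)\;\geq\;\delta\inf_{g\in G}\big\{\rho_{\hat U}(gx)+E(g(x,\alpha))\big\}-C\rho_{\hat U}(x).
$$
\end{thmB}

This will imply that the metric on $\lambda$ with weight $\varphi$ is tame. The next criterion then applies. It assumes neither properness nor normality.

\begin{thmC}
Let $\Lambda$ be a line bundle with a continuous Hermitian metric on a separated algebraic space $T$ of finite type over $\C$. Assume that:

{\rm(i)} for every morphism from an affine variety to $T$, and every trivialization of the pull-back of $\Lambda$, the weight of the metric is tame;

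{\rm(ii)} every irreducible closed subspace of $T$ has a smooth dense Zariski open subset on which the metric is smooth with positive curvature.

\noindent Then $T$ is a scheme and $\Lambda$ is ample.
\end{thmC}

The idea of deducing quasi-projectivity from the Weil--Petersson metric appears in \cite{ST} (but see \cite{K1}) and \cite{LWX}. The induction in Theorem C is modelled on \cite{CT} and \cite{BBT}, where the positivity lives on a fixed compactification. Tameness replaces that assumption.

\section{Estimates with logarithmic constants}

We use two forms of the \L ojasiewicz inequality \cite[\S2.6]{BCR}. First, a locally bounded semialgebraic function on $Y$ is {\it polynomially bounded}, that is, at most $e^{C\rho_Y}$ in absolute value. Second, if $f,f'$ are continuous and semialgebraic and $f$ vanishes wherever $f'$ does, then $|f|^C\leq e^{C\rho_Y}|f'|$ for some $C$. Consequently tameness is independent of the choices made, and is preserved by pull-backs.

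\begin{lem}\label{tame}
Let $f$ be continuous on $Y$. Suppose that for each $\ep>0$ there is $f_\ep$, with $e^{f_\ep}$ semialgebraic, such that $|f-f_\ep|\leq\ep\rho_Y+C_\ep$. Then $f$ is tame. In particular, continuous model functions are tame.
\end{lem}

\begin{proof}
Since $f_1$ is locally bounded, $|f|\leq C\rho_Y$. Let $\ep$ be rational. For $|y-y'|\leq1$ we have $\rho_Y(y')\leq C_0\rho_Y(y)$. The set of such pairs with
$$
|f_\ep(y)-f_\ep(y')|\geq(1+C_0)\ep\rho_Y(y)+2C_\ep+1
$$
is semialgebraic. On it $|f(y)-f(y')|\geq1$, so its closure misses the diagonal. Hence $|y-y'|>e^{-N\rho_Y(y)}$ on it, for some $N$. For all closer pairs, $|f(y)-f(y')|\leq C\ep\rho_Y(y)+C'_\ep$. The constant $C'_\ep$ is absorbed outside a compact set, and on a compact set $f$ is uniformly continuous.
\end{proof}

Now let $x\in\hat H$ and $\rho=\rho_{\hat H}(x)$. Constants denoted by $C$ are independent of $x$, and also of the integer $m$ below unless written $C_m$. Let $\cK_x$ be the space of positive currents $\alpha=\omega_x+dd^cu$ of finite energy. Put $\MA(\alpha)=\alpha^n/V$ and $dV=\MA(\omega_x)$, and let $\cE$ be the Monge--Amp\`ere energy. For $\beta=\omega_x+dd^cv$, put
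\begin{align*}
E(\beta,\alpha)&=\cE(u)-\cE(v)+\int(v-u)\MA(\alpha),\\
I(\beta,\alpha)&=\int(v-u)\{\MA(\alpha)-\MA(\beta)\}.
\end{align*}
Thus $E(x,\alpha)=E(\omega_x,\alpha)$. Let $d_1$ be the Darvas distance between potentials normalized by $\cE=0$. With constants depending only on $n$, we have (\cite{BBEGZ}, \cite{Da}, \cite[Appendix A]{BBJ})
\begin{gather}
\frac{I}{n+1}\leq E\leq I\leq Cd_1,\qquad I(\alpha,\beta)\leq C\{I(\alpha,\gamma)+I(\gamma,\beta)\},\label{qt}\\
\Big|\int(u-v)\{\MA(\alpha')-\MA(\beta')\}\Big|\leq C\,I(\alpha,\beta)^aI(\alpha',\beta')^a\,r^{1-2a}.\label{hol}
\end{gather}
Here $a=2^{-n}$, and $I(\omega_x,\cdot)\leq r$ for all four currents.

We write $\cM(x,\alpha)=e(x)+\Ent(\alpha)+\cR(\alpha)$. Here $e(x)=\cM(x,\omega_x)$, the term $\Ent(\alpha)$ is the entropy of $\MA(\alpha)$ relative to $dV$, and
$$
\cR(\alpha)=\bar S\,\cE(u)-\frac1V\sum_{j=0}^{n-1}\int u\,\Ric(\omega_x)\wedge\alpha^j\wedge\omega_x^{n-1-j}.
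$$
The following facts will be used.

\smallskip
(K1) This formula extends $\cM$ to a lower semicontinuous function on $\cK_x$ with the same infimum. It is convex along finite energy geodesics \cite{BB}, \cite{BDL1}.

(K2) A probability measure of finite entropy is $\MA(\alpha)$ for a unique $\alpha\in\cK_x$, and sets of bounded entropy are relatively compact for $d_1$ \cite{BBEGZ}. The minimizers of $\cM$ on $\cK_x$ are exactly the cscK metrics \cite{BB}, \cite{CC}.

(K3) If $x$ is cscK, then $G_x$ is reductive, and $\cM(x,\alpha)\geq\delta\inf_{g\in G_x}E(x,g_*\alpha)-C$ for constants $\delta,C>0$ depending on $x$ \cite{DR}, \cite{BDL2}. (A cscK metric has the same orbit under $\operatorname{Aut}^0(X)$ as under the identity component of $G_x$.)

(K4) For a flat projective family of varieties, the Deligne pairing of smooth metrics is continuous \cite{Mo}.

\smallskip
The Gauss map identifies $K\otimes\cO(n+1)$, as a Hermitian line bundle, with the pull-back of the Pl\"ucker bundle. So $\Ric(\omega_x)=(n+1)\omega_x-\gamma_x$ with $\gamma_x\geq0$, and $e$ is a combination of Deligne pairings of Fubini--Study metrics. Apply (K4) to a flat compactification of the family of graphs of the Gauss maps. This shows that $e$ is a continuous model function, and hence tame.

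Choose $m_0$ such that $\cO(m_0-n-1)\otimes K^{-1}$ is globally generated without higher cohomology on all $X_x$, and such that forms of degree $m>m_0$ restrict onto $H^0(X_x,\cO(m))$. A continuous semialgebraic metric on the direct image of the former bundle gives that bundle a metric of curvature $\gamma'_x\geq0$. This metric is polynomially comparable with the one induced by $\omega_x$. Hence $\omega'_x:=(\omega_x+\gamma_x+\gamma'_x)/(m_0+1)$ has a potential bounded by $C\rho$, and $\pm\Ric(\omega_x)\leq C\omega'_x$. Note also that $X_x$ is a graph with bounded derivatives over its tangent space on every ball of radius $e^{-C\rho}$.

\begin{lem}\label{ot}
Let $\alpha=\omega_x+dd^cu\in\cK_x$ with $\sup u=0$.

{\rm(i)} For $m>m_0$ and $z\in X_x$, there is $s\in H^0(X_x,\cO(m))$ with
$$
|s(z)|^2=e^{(m-m_0)u(z)},\qquad\int|s|^2e^{-(m-m_0)u}dV\leq e^{C\rho}.
$$

{\rm(ii)} $\int e^{-bu}dV\leq e^{C\rho}$ for a fixed $b>0$.

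{\rm(iii)} $\log\int e^{-tu}dV\leq C_t\{E(x,\alpha)+\rho\}$ for every $t>0$.
\end{lem}

\begin{proof}
(i) This is Demailly's argument \cite{Dem}. Write
$$
\cO(m)\otimes K^{-1}=\cO(m-m_0)\otimes\{\cO(m_0-n-1)\otimes K^{-1}\}\otimes\cO(n+1),
$$
with metrics of curvature $(m-m_0)\alpha$, $\gamma'_x$ and $(n+1)\omega_x$. Extend from $z$ to a ball of radius $e^{-C\rho}$ by the Ohsawa--Takegoshi theorem, whose constant is independent of the weight. Cut off, and solve $\dbar$ with the additional weight $n\log\sum|l_i|^2$, where the $l_i$ are orthonormal linear forms defining $z$. The curvature is at least $\omega_x$, and every loss is at most $e^{C\rho}$.

(ii) Apply (i) with $m=m_0+1$ at a maximum point of $u$. This gives $s$ with $\sup|s|=1$ and $\int|s|^2e^{-u}dV\leq e^{C\rho}$. By H\"older's inequality, it suffices to bound $\int|s|^{-2b'}dV$ by $e^{C\rho}$ for a fixed $b'>0$. Nonzero sections of $\cO(m_0+1)$ vanish to order at most a fixed $d$. By \L ojasiewicz, the $d$-jet of $s$ at any point has norm at least $e^{-C\rho}$. So on a ball of radius $e^{-C'\rho}$, the Taylor polynomial of degree $d$ dominates the remainder in the supremum norm. The supremum of $|s|$ on that ball is therefore at most a fixed multiple of its supremum on the quarter ball, and the latter is at least $e^{-C''\rho}$. The local Skoda estimate \cite[Theorem 4.4.5]{Ho} gives the bound on a smaller ball. Finally, $e^{C\rho}$ such balls cover $X_x$.

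(iii) We follow \cite{DGL}. By approximation let $u$ be smooth, and let $t\geq1$. The largest $\omega_x$-psh function $w\leq tu$ has Monge--Amp\`ere measure at most $t^n\MA(\alpha)$, carried by $\{w=tu\}$. Hence
$$
\sup w\geq t^{n+1}\int u\,\MA(\alpha)\geq-Ct^{n+1}\{E(x,\alpha)+\rho\},
$$
where we used (ii) to bound $\int u\,dV$. Now apply (ii) to $w-\sup w$.
\end{proof}

By (ii) and the inequality $\int f\,\MA(\alpha)\leq\Ent(\alpha)+\log\int e^fdV$, we get
\begin{equation}\label{ent}
\begin{gathered}
E(x,\alpha)\leq-\int u\,\MA(\alpha)\leq C\{\Ent(\alpha)+\rho\},\\
d_1(\omega_x,\alpha)\leq C\{E(x,\alpha)+\rho\}.
\end{gathered}
\end{equation}

\begin{lem}\label{R}
If $r\geq\rho$ and $E(x,\alpha),E(x,\beta)\leq r$, then
$$
|\cR(\alpha)-\cR(\beta)|\leq C\,I(\alpha,\beta)^ar^{1-a}.
$$
In particular,
\begin{equation}\label{ME}
|\cM(x,\alpha)-\Ent(\alpha)|\leq C\{E(x,\alpha)+\rho\}.
\end{equation}
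\end{lem}

\begin{proof}
Normalize the potentials $u,v$ so that $0$ is a median of $u-v$ for $dV$. The difference $\cR(\alpha)-\cR(\beta)$ is the integral of $u-v$ against a signed measure bounded by $C\mu$, where $\mu=\MA((\alpha+\beta+\omega'_x)/3)$. Put $w=\max(u,v)$. Then $I(\alpha,\omega_x+dd^cw)\leq I(\alpha,\beta)$. The normalized restriction $\mu_0$ of $dV$ to $\{u\geq v\}$ has entropy at most $\log2$. By \eqref{ent}, it is the Monge--Amp\`ere measure of a current with $E\leq C\rho$. As $\int(w-u)\,d\mu_0=0$, \eqref{hol} gives $\int(w-u)\,d\mu\leq CI(\alpha,\beta)^ar^{1-a}$. The same holds for $w-v$, and $|u-v|=(w-u)+(w-v)$.
\end{proof}

Let $\Gamma_m$ be the variety of bases $h=(h_i)$ of the space of forms of degree $m$ on $\C^{p+1}$, and put $\|h\|=\rho_{\Gamma_m}(h)$. Let $v_h=m^{-1}\log(\sum|h_i(z)|^2/|z|^{2m})$. Then $\omega_h=\omega_{FS}+dd^cv_h$ is a K\"ahler form on $\PP^p$, which we restrict to each $X_x$.

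\begin{prop}\label{app}
Let $m>m_0$, $r\geq\rho$ and $\Ent(\alpha)\leq r$. Then there is $h\in\Gamma_m$ with $\|h\|\leq C_mr$ and $E(\omega_h,\alpha)\leq\ep_mr$, where $\ep_m=Cm^{-1}\log m$.
\end{prop}

\begin{proof}
Let $\sup u=0$, and take an orthonormal basis of $H^0(X_x,\cO(m))$ for $\int|s|^2e^{-(m-m_0)u}dV$. By Lemma \ref{ot}(iii) and \eqref{ent}, this norm is within a factor $e^{C_mr}$ of the quotient norm coming from forms on $\C^{p+1}$. Lift the basis orthogonally to the ideal of $X_x$, and add an orthonormal basis of that ideal in degree $m$. This gives $h$ with $\|h\|\leq C_mr$.

By Lemma \ref{ot}(i), $v_h\geq u-C\rho/m$ on $X_x$. Hence $\cE(u)-\cE(v_h)\leq C\rho/m$. Since $\int e^{mv_h-(m-m_0)u}dV=h^0(\cO(m))$, the entropy inequality and \eqref{ent} give $\int(v_h-u)\MA(\alpha)\leq C(r+\log m)/m$.
\end{proof}

\begin{prop}\label{tra}
Given $\ep>0$ and $m_1$, there is $N$ with the following property. Let $r\geq\rho$ and $|x-x'|\leq e^{-Nr}$. Then for each $\alpha\in\cK_x$ with $\Ent(\alpha)\leq r$, there is $\alpha'\in\cK_{x'}$ such that the quantities
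$$
\Ent,\qquad\cM,\qquad E(\omega_h,\cdot)\quad(h\in\Gamma_1\cup\Gamma_{m_1},\ \|h\|\leq r)
$$
differ by at most $\ep r$ at $(x,\alpha)$ and $(x',\alpha')$.
\end{prop}

We call $\alpha'$ the {\it transplant\/} of $\alpha$.

\begin{proof}
By \L ojasiewicz and Cauchy's estimates, the nearest point map $F:X_x\to X_{x'}$ is a diffeomorphism within $e^{-N'r}$ of the inclusion in the $C^3$-norm, where $N'\to\infty$ with $N$. Define $\alpha'$ by $\MA(\alpha')=F_*\MA(\alpha)$. The entropies differ by at most $\ep r$ for large $N$.

Fix $m$ with $\ep_m\leq\ep$. Consider $h$ of level $1$, $m_1$ or $m$, with $\|h\|\leq C_mr$. The derivatives of $v_h$ up to order three are at most $e^{C_m'r}$. So for large $N$, the quantities $\int v_h\MA(\alpha)$, $\cE(v_h)$ and $\cR(\omega_h)$ change by at most $\ep r$ in passing to $(x',\alpha')$. We have
$$
E(\omega_h,\alpha)=E(x,\alpha)+\int v_h\MA(\alpha)-\cE(v_h).
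$$
Take the infimum over $h$ of level $m$, and use Proposition \ref{app} on both fibres. This gives $|E(x,\alpha)-E(x',\alpha')|\leq C\ep r$. The identity then gives the same estimate for every $E(\omega_h,\cdot)$.

Choose $h$ with $E(\omega_h,\alpha)\leq\ep r$. Then $E(\omega_h,\alpha')\leq C\ep r$, and Lemma \ref{R} on both fibres yields $|\cR(\alpha)-\cR(\alpha')|\leq C\ep^ar$. Since $e$ is tame, the result follows after renaming $\ep$.
\end{proof}

In particular, $\varphi$ is upper semicontinuous on $\hat H$.

\begin{lem}\label{frame}
Let $Q\subset H$ be compact. Suppose that $x_j,\,g_jx_j\in Q$, and that $E(x_j,\alpha_j)$ and $E(g_j(x_j,\alpha_j))$ are bounded. Then $\{g_j\}$ is relatively compact in $G$.
\end{lem}

\begin{proof}
Represent $g_j$ by matrices of norm one. Assume that $g_j\to g_\infty$ and $x_j\to x_\infty$. The potentials $v_j=\log(|g_jz|^2/|z|^2)$ on $X_{x_j}$ have bounded supremum, and have bounded energy by \eqref{qt}. By Lemma \ref{ot}(iii) and Fatou's lemma, $|g_\infty z|^{-2n}$ is integrable on $X_{x_\infty}$. So $g_\infty z$ has no zero there, and $g_jX_{x_j}\to g_\infty X_{x_\infty}$. Since $Q$ is compact, this limit spans $\PP^p$. Hence $g_\infty$ is invertible.
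\end{proof}

\section{Neighborhoods of a cscK point}

Parts (a) and (b) of Corollary \ref{loc} below are close to results of \cite{Sz}, \cite{CS} and \cite{DN}. We give a variational proof, because it also yields the inequality (c).

Let $x_0$ be a cscK point and $G_0=G_{x_0}$. Since $G_0$ is reductive, there is a Luna slice \cite{AHR}. This is a locally closed affine $G_0$-invariant subscheme $S\subset H$ through $x_0$, transversal to $Gx_0$, such that $G\times_{G_0}S\to H$ is \'etale. Embed $S$ as a closed subscheme of a $G_0$-module, with $x_0=0$, and fix a norm $|\cdot|$.

Let $q_0:S\to S\git G_0$ be the quotient map, and put $\cN=q_0^{-1}(q_0(x_0))$. A {\it saturated neighborhood\/} of $x_0$ is the preimage of a Euclidean neighborhood of $q_0(x_0)$. Given any neighborhood of $x_0$, every orbit in a small enough saturated neighborhood meets it \cite{Ne}.

As $\varphi$ is invariant and finite over $x_0$, the character of $G_0$ on the fibre of $k\lambda$ has modulus one. By our choice of $k$ it is trivial. After shrinking $S$, an invariant section lifts $S$ equivariantly to $\hat H$. Put $\varphi_0=\varphi(x_0)$.

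\begin{lem}\label{null}
If $s\in\cN$, then $\varphi(s)=\varphi_0$. Moreover $s$ is cscK only if $s=x_0$.
\end{lem}

\begin{proof}
Upper semicontinuity gives $\varphi(s)\leq\varphi_0$. Choose a one-parameter subgroup $\tau$ of $G_0$ with $\tau(t)s\to x_0$ as $t\to0$. Extend a cscK potential on $X_{x_0}$ smoothly to $\PP^p$, restrict it to $X_{\tau(t)s}$, and pull back the resulting metric to $X_s$. We obtain K\"ahler forms $\alpha_t$ with $\cM(s,\alpha_t)\to\varphi_0$. Their potentials are $O(\log|t|^{-1})$, and their scalar curvatures satisfy $S(\alpha_t)-\bar S=O(|t|)$. For any K\"ahler form $\alpha$, Chen's inequality \cite{Ch} states
$$
\cM(s,\alpha)\geq\cM(s,\alpha_t)-d_2(\alpha,\alpha_t)\,\|S(\alpha_t)-\bar S\|_{L^2},
$$
where $d_2$ is the Mabuchi distance. Letting $t\to0$, we get $\varphi(s)\geq\varphi_0$.

Suppose that $s$ is cscK. By (K3) there are $a_t\in G_s$ with $E(s,a_{t*}\alpha_t)$ bounded. By Lemma \ref{frame}, $\tau(t)a_t^{-1}$ stays in a compact set, so $x_0\in Gs$. But $x_0$ is isolated in $S\cap Gx_0$, and $\tau(t)s\to x_0$. Hence $s=x_0$.
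\end{proof}

\begin{prop}\label{trap}
There is $R>0$ such that, for each $r_0>0$, there are $\eta>0$ and a saturated neighborhood $W$ with the following property. If $s\in W$, then $\varphi(s)<\varphi_0+\eta/2$. If also $\cM(s,\alpha)\leq\varphi_0+\eta$, then
$$
|gs|\leq r_0\quad\text{and}\quad E(g(s,\alpha))\leq R\qquad\text{for some }g\in G_0.
$$
\end{prop}

\begin{proof}
By (K3), choose $R$ such that every cscK metric on $X_{x_0}$ has a $G_0$-translate with $E\leq R/2$. Put
$$
\kappa(s,\alpha)=\inf_{g\in G_0}\max\{\,|gs|/r_0,\ E(g(s,\alpha))/R\,\}.
$$
By \eqref{qt} and \eqref{hol}, $\min(\kappa,2)$ is $d_1$-continuous in $\alpha$. We claim that, for suitable $\eta$ and $W$, no pair with $s\in W$ and $\cM\leq\varphi_0+\eta$ has $\kappa=1$.

Otherwise there are pairs $(s_j,\alpha_j)$ with $\kappa=1$, $q_0(s_j)\to q_0(x_0)$ and $\limsup\cM\leq\varphi_0$. After translating by $G_0$, we may assume that $s_j\to s\in\cN$ and $E(s_j,\alpha_j)\leq2R$. The entropies are bounded by \eqref{ME}. By Lemma \ref{null}, the transplants of $\alpha_j$ to $X_s$ form a minimizing sequence. By (K1) and (K2), a subsequence converges to a cscK metric $\alpha$. Hence $s=x_0$. Choose $g\in G_0$ with $E(x_0,g_*\alpha)\leq R/2$. Then $gs_j\to x_0$, and $\limsup E(g(s_j,\alpha_j))\leq R/2$ by Proposition \ref{tra}. This contradicts $\kappa=1$.

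Shrink $W$, and transplant a cscK metric from $x_0$. Then each $s\in W$ carries a current with $\kappa<1$ and $\cM<\varphi_0+\eta/2$. The set $\{\cM(s,\cdot)\leq\varphi_0+\eta\}$ is connected by (K1). So $\kappa<1$ on all of it.
\end{proof}

For a $G$-invariant Zariski open set $H'\subset\hat H$ containing $\hat U$, put
$$
\ell(x,\alpha)=\inf_{g\in G}\{\rho_{H'}(gx)+E(g(x,\alpha))\},\qquad x\in H'.
$$

\begin{cor}\label{loc}
{\rm(a)} The function $\varphi|_S$ is continuous at $x_0$. In a small saturated neighborhood, all closed $G_0$-orbits are cscK. Hence $U$ is open in the Euclidean topology.

{\rm(b)} Let $S'$ be a slice at a cscK point $x_1$. Suppose that $s_j\to x_0$ in $S$, that $s'_j\to x_1$ in $S'$, and that $s'_j=\gamma_js_j$ in $H$ with $\gamma_j\in G$. Then $x_1\in Gx_0$. If $(S',x_1)=(S,x_0)$, then $\gamma_j\in G_0$ for large $j$.

{\rm(c)} Every point of $\hat U$ has a neighborhood on which $\cM\geq\delta\ell-C$ for some $\delta,C>0$.
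\end{cor}

\begin{proof}
Let $s_j\to x_0$, and choose $\alpha_j$ with $\cM(s_j,\alpha_j)\leq\max\{\varphi(s_j)+1/j,-j\}$. Proposition \ref{trap}, with $r_0\to0$, gives $g_j\in G_0$ such that
\begin{equation}\label{gj}
g_js_j\to x_0,\qquad E(g_j(s_j,\alpha_j))\leq R\quad\text{for large }j.
\end{equation}

(a) Transplanting these pairs to $x_0$ shows that $\liminf\varphi(s_j)\geq\varphi_0$. Next let $s\in W$ have a closed orbit. Then $G_0s\cap\{|\cdot|\leq r_0\}$ is compact. So for a minimizing sequence on $X_s$, the elements $g$ of Proposition \ref{trap} are bounded modulo the stabilizer of $s$. Hence there is a minimizing sequence of bounded entropy, and $s$ is cscK by (K1) and (K2).

(b) The current $\gamma_{j*}\alpha_j$ is almost minimizing on $X_{s'_j}$. So there are $g'_j\in G_{x_1}$ satisfying the analogue of \eqref{gj}. By Lemma \ref{frame}, a subsequence of $k_j=g'_j\gamma_jg_j^{-1}$ converges to some $k_\infty\in G$, and $k_\infty x_0=x_1$. If $x_1=x_0$ and $S'=S$, then $k_\infty\in G_0$. Since $G\times_{G_0}S\to H$ is injective near $[1,x_0]$, we get $k_j\in G_0$ for large $j$ in the subsequence. This applies to every subsequence, which proves (b).

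(c) Take $r_0$ so small that $B=S\cap\{|\cdot|\leq r_0\}$ lies in $U$. Put $\Sigma(t)=\{\alpha\,;\,\cM(s,\alpha)\leq\varphi_0+t\}$. By Lemma \ref{null}, each point of the compact set $\cN\cap B$ carries a K\"ahler form with $\cM<\varphi_0+\eta/2$. Transplant finitely many of these and shrink $W$. Then every point of $W\cap B$ carries such a current with $E$ uniformly bounded. By Proposition \ref{trap} and \eqref{ent}, there is therefore $R'$ such that $\Sigma(\eta)$ lies within $d_1$-distance $R'$ of $\Sigma(\eta/2)$, for all $s\in W$. By (a), we may assume that $\varphi\geq\varphi_0-1$ on $W$.

Let $d$ be the distance from $\alpha$ to $\Sigma(\eta/2)$, and choose $\beta\in\Sigma(\eta/2)$ with $d_1(\beta,\alpha)\leq d+1$. Proposition \ref{trap} for $\beta$, together with \eqref{qt}, gives $\ell(s,\alpha)\leq C(d+1)$. Suppose that $d>R'+2$, and consider the point at distance $R'+2$ from $\beta$ on the geodesic to $\alpha$. Its distance from $\Sigma(\eta/2)$ is at least $R'+1$, so it is not in $\Sigma(\eta)$. By convexity,
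$$
\cM(s,\alpha)\geq\varphi_0-1+\eta d/(2R'+4).
$$
This proves the inequality on $W$. The same argument applies on $tW$, locally uniformly in the fibre coordinate $t\in\C^*$ of $\hat H$. The $G$-translates of these sets, as $x_0$ varies, cover $\hat U$ by open sets.
\end{proof}

\section{Proof of Theorem B}

We first recall a curvature formula. Consider a holomorphic disc in $\hat H$ with coordinate $t$. Take a smooth metric on $\cO(1)$ over the family, whose curvature $\Omega$ restricts to K\"ahler forms $\alpha$ on the fibres. Let $v$ be the lift of $\partial/\partial t$ that is $\Omega$-orthogonal to the fibres, and put $c=\Omega(v,\bar v)$. The curvature of a Deligne pairing is the fibre integral of the product of the curvatures. The curvature $\varrho$ of $K$ satisfies $\int\varrho(v,\bar v)\alpha^n=\int|\dbar v|^2\alpha^n$ (cf.\ \cite{FS}). Hence, up to a positive normalizing constant,
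\begin{equation}\label{wp}
\partial_t\partial_{\bar t}\,\cM=\int\{|\dbar v|^2-(S(\alpha)-\bar S)\,c\}\,\MA(\alpha).
\end{equation}
Let $\chi$ be the curvature of another metric on $\cO(1)$, and let $w$ be the local weight which it induces on $\langle\cO(1),\dots,\cO(1)\rangle/((n+1)V)$. In the same way,
\begin{equation}\label{tw}
\partial_t\partial_{\bar t}\,\{E(\chi,\alpha)+w\}=\int\{\chi(v,\bar v)+(\tr_\alpha\chi-n)\,c\}\,\MA(\alpha).
\end{equation}

By \eqref{ME} and \eqref{qt}, there is $A\geq1$, independent of $m$, such that
\begin{equation}\label{coer}
\cM(x,\alpha)+A\,E(\omega_h,\alpha)\geq\Ent(\alpha)+E(\omega_h,\alpha)-C_m(\rho+\|h\|)
\end{equation}
for all $h\in\Gamma_m$. Define a function on $\hat H\times\Gamma_m$ by
$$
\Phi(x,h):=\inf_\alpha\,\{\cM(x,\alpha)+A\,E(\omega_h,\alpha)\}\;\geq\;\varphi(x).
$$

\begin{prop}\label{phi}
Let $Y$ be a resolution of the reduced variety $\hat H\times\Gamma_m$. For each $\ep'>0$, there is a model function $\tilde\Phi$ on $Y$ with $|\Phi-\tilde\Phi|\leq\ep'\rho_Y+C$.
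\end{prop}

\begin{proof}
By \eqref{coer}, $|\Phi|\leq C_m(\rho+\|h\|)$, and almost minimizers have entropy at most $C_m(\rho+\|h\|)$. So $\Phi$ is tame by Proposition \ref{tra}.

The functional \eqref{coer} is coercive. By \cite[Theorem 4.1]{CC}, there is a K\"ahler solution of $S(\alpha)-\bar S=A(\tr_\alpha\omega_h-n)$, and every solution is a minimizer by convexity. The second variation at a solution is positive definite modulo constants, because $\omega_h>0$. So the solutions depend smoothly on the point of $Y$. The form $\chi=\omega_h$ is semipositive on the total space of the family. Adding \eqref{wp} and $A$ times \eqref{tw}, we see that $\Phi+Aw$ is plurisubharmonic.

By (K4), choose a smooth compactification $\bar Y$, with boundary divisor $D$, on which the Deligne pairing extends with continuous weights $w$. For a large integer $C_1$, the local functions $f=\Phi+Aw+C_1\log|s_D|^2$ extend across $D$ as psh functions. Here $s_D$ is a local equation. Their multiplier ideals $\mathcal J(jf)$ glue to a coherent ideal on $\bar Y$, which is trivial on $Y$. Demailly's local approximations $f_j$ \cite{Dem} have the singularities of $\mathcal J(jf)^{1/j}$, and satisfy
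$$
f(y)-C/j\;\leq\;f_j(y)\;\leq\;\sup_{B(y,t)}f+Cj^{-1}(1+\log t^{-1}).
$$
Take $t=e^{-N\rho_Y(y)}$. Tameness gives $|f-f_j|\leq(\ep+CN/j)\rho_Y+C$, where $N$ depends on $\ep$ only. Take $\ep$ small and then $j$ large, and blow up $\mathcal J(jf)$.
\end{proof}

\begin{lem}\label{qe}
Let $\pi:Y\to Z$ be a morphism of varieties, and $F$ a model function on $Y\times G$. Let $Z_F$ be the set of points of $Z$ having a Euclidean neighborhood over which $\sup_gF(y,g)$ is bounded below. Then $Z_F$ is Zariski open.
\end{lem}

\begin{proof}
After a bounded change of $F$, we may assume that $e^F$ is semialgebraic. Let $\mathbb K$ be the field of complex Puiseux series in $t$. It is algebraically closed, and is obtained from the real closed field of real Puiseux series by adjoining $\sqrt{-1}$. For a $\mathbb K$-point $(y,g)$, let $F^\natural(y,g)$ be the order along it of the divisor defining $F$. Then $e^{F(y,g)}$ is infinitesimal exactly when $F^\natural(y,g)<0$.

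By the Tarski--Seidenberg principle, $z\notin Z_F$ if and only if there is $y\in Y(\mathbb K)$ such that $\pi(y)$ specializes to $z$, and $F^\natural(y,g)<0$ for all $g\in G(\mathbb K)$. This is a first-order condition on $z$ in the language of valued fields, with parameters in $\C$. Algebraically closed nontrivially valued fields admit quantifier elimination \cite{Ro}. So in affine charts the condition is a Boolean combination of inequalities $\operatorname{ord}f_1(z)\geq\operatorname{ord}f_2(z)$, with $f_1,f_2$ complex polynomials. At complex points these orders are $0$ or $\infty$. Hence $Z_F$ is constructible. It is also open in the Euclidean topology, and therefore Zariski open.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $H'$ and $\ell$ be as in Corollary \ref{loc}, and let $\delta>0$ be a small rational number. We shall choose $m$, and then a rational $\ep'>0$, depending on $\delta$. Let $Y$ and $\tilde\Phi$ be as in Proposition \ref{phi}, restricted over $H'$. Write $(x_y,h_y)$ for the image of $y\in Y$. On $Y\times G$ consider
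$$
F(y,g')=\tilde\Phi(y)+\ep'\rho_Y(y)-\delta\{\rho_{H'}(g'x_y)+E(g'(x_y,\omega_{h_y}))\}.
$$
The term $E$ is a combination of Deligne pairings of Fubini--Study metrics. So $F$ is a model function by (K4). Apply Lemma \ref{qe} to the variety of triples $(x,g,y)$ with $x_y=gx$, mapped to $x\in H'$. We obtain a Zariski open set $Z_\delta\subset H'$, and a function $C_\delta:H'\to[0,\infty]$ which is locally bounded on $Z_\delta$. We may take $e^{C_\delta}$ semialgebraic, and
\begin{equation}\label{Q}
\Phi(y)+2\ep'\rho_Y(y)\geq\delta\,\ell(x_y,\omega_{h_y})-C_\delta(x)\qquad\text{for all $y$ with }x_y\in Gx.
\end{equation}

{\it Step 1. The sets $Z_\delta$ cover $\hat U$.} Near a point of $\hat U$, we have $\cM\geq\delta_1\ell-C$ by Corollary \ref{loc}(c), and we may take $\delta_1\leq1$. By \eqref{qt},
$$
\ell(x_y,\omega_{h_y})\leq C\{\ell(x_y,\alpha)+E(\omega_{h_y},\alpha)\}
$$
with $C$ depending only on $n$. Hence $\Phi(y)\geq(\delta_1/C)\,\ell(x_y,\omega_{h_y})-C'$ for $y$ over the orbits of nearby points. So the point lies in $Z_\delta$ for small $\delta$, whatever $m$ and $\ep'$ are.

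{\it Step 2. For suitable $m$ and $\ep'$, there are $\delta',C>0$ such that}
\begin{equation}\label{P}
\cM(x,\alpha)\geq\delta'\ell(x,\alpha)-C_\delta(x)-C.
\end{equation}
Write $\cM=\cM(x,\alpha)$, which we may assume finite, and $\ell=\ell(x,\alpha)$. Choose $g$ with $\rho_{H'}(gx)+E(g(x,\alpha))\leq\ell+1$. Let $r$ be the sum of $\Ent(g_*\alpha)$, $\rho_{\hat H}(gx)$ and $\rho_{H'}(gx)$. By \eqref{ME}, $r\leq\cM+C_1\ell$, with $C_1$ independent of $m$. Proposition \ref{app} gives $y$ over $gx$ with $\rho_Y(y)\leq C_mr$ and $E(\omega_{h_y},g_*\alpha)\leq\ep_mr$. Thus
$$
\Phi(y)\leq\cM+A\ep_mr,\qquad\ell\leq C_2\{\ell(x_y,\omega_{h_y})+\ep_mr\},
$$
with $C_2$ depending only on $n$. Put $\tau=(A+\delta)\ep_m+2\ep'C_m$. Then \eqref{Q} gives
$$
(1+\tau)\cM\geq(\delta/C_2-\tau C_1)\,\ell-C_\delta(x).
$$
Choose $m$ and then $\ep'$ so that $\tau C_1\leq\delta/(2C_2)$. This proves \eqref{P}.

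{\it Step 3. Zariski openness.} Take $H'=\hat H$, and let $x\in Z_\delta$. By \eqref{P}, $\varphi(x)$ is finite, and $\ell$ is bounded along a minimizing sequence $\alpha_j$. Passing to a subsequence, we find $g_j$ such that $g_jx\to x'\in\hat H$ and $E(g_j(x,\alpha_j))$ is bounded. The transplants to $X_{x'}$ have bounded entropy, and their K-energies tend to $\varphi(x)$. By upper semicontinuity, $\varphi(x')\geq\varphi(x)$. So they form a minimizing sequence, and $x'$ is cscK by (K1) and (K2). Hence $x\in\hat U$. Together with Step 1, this shows that $\hat U=\bigcup Z_\delta$. Thus $U$ is Zariski open.

{\it Step 4. Uniformity.} Now take $H'=\hat U$. Finitely many of the Zariski open sets $Z_\delta$ cover $\hat U$. The minimum of the corresponding functions $C_\delta$ is locally bounded on $\hat U$, and its exponential is semialgebraic. So it is at most $C\rho_{\hat U}$, and \eqref{P} gives the required inequality.
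\end{proof}

\section{Proof of Theorem C}

Let $Z$ be a reduced affine scheme, quasi-finite over $T$, with a trivialization of $\Lambda$. Let $\psi$ be the weight of the metric on $Z$. For a closed embedding of $Z$ in an affine space, put $\rho=1+\log(1+|z|^2)$. We call $f\in\cO(Z)$ {\it small of weight $k\geq1$} if
$$
|f|^2e^{-k\psi}\leq Ce^{-c\rho}\qquad\text{for some }c,C>0.
$$

\begin{prop}\label{ext}
Every small function on a reduced closed subscheme $Y\subset Z$ has a power which extends to a small function on $Z$, of the corresponding weight.
\end{prop}

\begin{proof}
We use Noetherian induction on $Z$. Let $Z_1$ be a component of $Z$ not contained in $Y$, and put $d=\dim Z_1$. If $d=0$, apply the induction hypothesis to $Z\setminus Z_1$ and extend by zero. So let $d>0$.

By (ii), choose $a\in\cO(Z)$ such that $Z'=\{a\neq0\}$ is a nonempty smooth open subset of $Z_1$, disjoint from $Y$ and from the other components. We arrange that $\psi$ is smooth and strictly psh on $Z'$, and that there is an \'etale map $w:Z'\to\C^d$. Let $dm$ be the pull-back of Lebesgue measure, and put $\rho'=\rho+\log(1+|a|^{-2})$.

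Given $\ep>0$, tameness provides $N_\ep$ with the following property. On the coordinate ball $B_z$ of radius $e^{-N_\ep\rho'(z)}$ about $z\in Z'$, the function $\psi$ varies by at most $\ep\rho'(z)$, and $\rho'$ by at most $1$. So for $f$ holomorphic on $B_z$,
\begin{equation}\label{mean}
|f(z)|^2e^{-k\psi(z)}\leq e^{(k\ep+C_\ep)\rho'(z)}\int_{B_z}|f|^2e^{-k\psi}dm.
\end{equation}
We also use H\"ormander's estimate on the Stein manifold $Z'$ (\cite{Ho}, \cite{Dem}). For a psh function $\Psi$ and a closed $(0,1)$-form $\theta$, it gives a solution of $\dbar u=\theta$ with
\begin{equation}\label{hor}
\int|u|^2e^{-\Psi}(1+|w|^2)^{-2}dm\leq\int|\theta|^2e^{-\Psi}dm,
\end{equation}
provided the right-hand side is finite.

{\it Step 1. A nonzero small function on $Z'$.} Take a smooth projective compactification of $Z'$, with boundary divisor $D$. Since $\psi\leq C\rho'$, it extends to a positively curved singular metric on a multiple of $\cO(D)$. This metric has positive non-pluripolar mass. By \cite[Proposition 3.6]{DX}, a quasi-psh potential of positive mass dominates the potential of a K\"ahler current in the same class. Add a small multiple of $\log|s_D|^2$ to that potential. We obtain a psh function $\psi_1\not\equiv-\infty$ on $Z'$ with $\psi_1\leq\psi-c\rho'+C$.

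Apply \eqref{hor} with the weight $k_0\psi_1+d\log|w-w(z_0)|^2$, where $e^{-k_0\psi_1}$ is integrable near $z_0$. In the usual way this gives a holomorphic function $\sigma\neq0$ with $\int|\sigma|^2e^{-k_0\psi_1-C\rho'}dm<\infty$, where $C$ is independent of $k_0$. For large $k_0$, \eqref{mean} yields
\begin{equation}\label{sig}
|\sigma|^2e^{-k_0\psi}\leq Ce^{-c_0\rho'},\qquad c_0>0.
\end{equation}
Having polynomial growth, $\sigma$ is regular on $Z'$.

{\it Step 2. A tube.} For large $i$, the function $b=a^i\sigma$ extends to an element of $a\,\cO(Z)$. Its zero set $W$ is a proper closed subset containing $Y$. By induction, we may assume that the given function is a small function on $W$, of weight $k$. Lift it to $f\in\cO(Z)$.

By \L ojasiewicz, each point of the tube $\{|b|\leq2e^{-N\rho}\}$ lies within $e^{-N'\rho}$ of $W$, where $N'\to\infty$ with $N$. Since $\psi$ is tame and $f$ is a polynomial, we can fix $N$ so that
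\begin{equation}\label{tube}
|f|^2e^{-k\psi}\leq Ce^{-c\rho}\qquad\text{on the tube, for some }c>0.
\end{equation}
Let $\chi$ be a smooth function of $|b|^2e^{2N\rho}$ which is supported in the tube and equals $1$ where $|b|\leq e^{-N\rho}$. Where $|b|\geq e^{-N\rho}/4$, we have $\rho'\leq C\rho$ and $|\sigma|\geq e^{-C\rho}$.

{\it Step 3. The extension.} For positive integers $j$ and $l=l_0j$, with $kl_0\geq k_0$, put
$$
\Psi=(kl-k_0j)\psi+j\log|\sigma|^2,\qquad\theta=f^l\,\dbar\chi.
$$
By \eqref{tube}, $|\theta|^2e^{-\Psi}\leq C_j\,e^{(C+Cj-cl)\rho}$. So the right-hand side of \eqref{hor} is finite for all $j$, once $l_0$ is fixed large enough. Let $u$ be the solution, and put $s=\chi f^l-u$. Then $s$ is holomorphic on $Z'$. By \eqref{sig},
$$
\int|u|^2e^{-kl\psi+(c_0j-C)\rho'}dm<\infty.
$$

Fix $\ep$ small, independently of $j$, and then take $j$ large. Suppose first that $|b(z)|\leq e^{-N\rho(z)}/2$. After enlarging $N_\ep$, we have $\chi=1$ on $B_z$, so $u$ is holomorphic there. Then \eqref{mean} gives
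\begin{equation}\label{u}
|u|^2e^{-kl\psi}\leq C_j\,e^{-c_0j\rho'/2}\qquad\text{at }z.
\end{equation}
At the other points of $Z'$ we have $\rho'\leq C\rho$, and we apply \eqref{mean} to $s$, using \eqref{tube} for the term $\chi f^l$. In both cases $|s|^2e^{-kl\psi}\leq C_je^{-c'\rho}$ for some $c'>0$. In particular, $s$ is regular on $Z'$.

Near $W$ we have $s-f^l=-u$. This vanishes on $\{\sigma=0\}$, since $|u|^2/|\sigma|^{2j}$ is locally integrable. By \eqref{u}, it is locally $O(|a|^{c_0j/2})$ along $\{a=0\}$. A fixed power of $a$ multiplies the normalization of $\cO(Z_1)$, extended by zero, into $\cO(Z)$. Hence for large $j$, the function $s-f^l$ extends by zero to an element of $\cO(Z)$ vanishing on $W$. So $s$ is a small function on $Z$, of weight $kl$, and it equals $f^l$ on $W$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Suppose first that $T$ is a reduced scheme. Let $z\in T$, and let $Z$ be an affine open neighborhood on which $\Lambda$ is trivial. Proposition \ref{ext}, with $Y=\{z\}$, gives a section $s$ of some $\Lambda^k$ over $Z$ with $s(z)\neq0$. Its norm tends to zero at the boundary of $Z$ in $T$.

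Extend $s$ by zero. In an affine chart of $T$ it is locally bounded, so it generates a finite extension of the coordinate ring. This extension is trivial over $Z$. Thus $s$ vanishes on the zero set of the conductor, and a power of $s$ lies in the conductor. So a power of $s$ is a regular section on $T$. Its nonvanishing locus is an affine open neighborhood of $z$. Hence $\Lambda$ is ample. The same follows for a nonreduced scheme, by \cite[4.5.14]{EGA}.

In general, there is a finite surjection $T'\to T$ from a scheme \cite[16.6]{LMB}. The hypotheses pass to $T'$, so $T'$ is quasi-projective. The property that every finite set lies in an affine open subscheme descends along finite surjections of separated algebraic spaces of finite type \cite[Corollary 48]{K2}. So $T$ is a scheme, and the first case applies.
\end{proof}

\section{Proof of Theorem A}

By Theorem B, $U$ is an open subscheme of $H$. By Corollary \ref{loc}(b), the closure of each orbit in $U$ contains exactly one cscK orbit. Hence the closed orbits in $U$ are exactly the cscK orbits.

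\smallskip
{\it Step 1. The good moduli space.} We use \cite[Theorem 1.2]{AFS}. It states that a stack of finite type over $\C$ has a good moduli space if the following two conditions hold.

(1) Each closed point, with reductive isotropy group $G_0$, has an affine \'etale neighborhood $[S/G_0]$ with $S$ affine, which sends closed points to closed points and preserves their isotropy groups.

(2) The closure of each point has a good moduli space.

Take a slice $S\subset U$ at a cscK point $x_0$. The map $G\times_{G_0}S\to U$ is \'etale, and it is affine because its source is affine. By Corollary \ref{loc}(a),(b), there is a saturated neighborhood $W$ whose closed orbits are cscK, and such that
\begin{equation}\label{inj}
s,\gamma s\in W,\ \gamma\in G\quad\Longrightarrow\quad\gamma\in G_0.
\end{equation}
The points of $S$ at which (1) fails form a constructible set disjoint from $W$. Its image in $S\git G_0$ is constructible, and misses a Euclidean neighborhood of $q_0(x_0)$. So its Zariski closure misses $q_0(x_0)$. After shrinking $S$, condition (1) holds.

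For (2), let $Z$ be the closure of an orbit in $U$, and let $x_0\in Z$ be cscK. Every orbit in $Z$ has $x_0$ in its closure, and so meets $W$. By \eqref{inj}, the only closed $G_0$-orbit in $Z\cap W$ is $x_0$. Hence $Z_0=Z\cap W$ equals $Z\cap\cN$, and is both open and closed in $Z\cap S$. The map $G\times_{G_0}Z_0\to Z$ is \'etale and bijective, and so is an isomorphism. Thus $[Z/G]=[Z_0/G_0]$ with $Z_0$ affine, which proves (2).

We obtain a good moduli space $q:U\to\fM$, with $\fM$ an algebraic space of finite type. Its points are the closed orbits. The maps $S\git G_0\to\fM$ are \'etale at $q_0(x_0)$ by \cite[Th.\,5.1]{Al}. They are injective on a Euclidean neighborhood of that point by \eqref{inj}. So $\fM$ is locally separated. Its complex analytic space is Hausdorff by Corollary \ref{loc}(b). Hence $\fM$ is separated.

\smallskip
{\it Step 2. The metric.} The isotropy groups of closed orbits act trivially on $k\lambda$. So $k\lambda$ descends to a line bundle $\Lambda$ on $\fM$ \c{}\cite[Th.\,10.3]{Al}. Let $\hat\fM$ be the complement of its zero section, with the map $\hat q:\hat U\to\hat\fM$. By Lemma \ref{null}, $\varphi$ is constant on the fibres of $\hat q$. By Corollary \ref{loc}(a), it descends to a continuous function on $\hat\fM$. So $k\varphi$ defines a continuous metric on $\Lambda$. It remains to verify the hypotheses of Theorem C.

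\smallskip
{\it Step 3. Tameness.} An affine variety $Z$ over $\fM$, with a trivialization of $\Lambda$, is the same as a morphism $Z\to\hat\fM$. The function
$$
z\mapsto\min\{\rho_{\hat U}(x)\,;\ x\text{ lies over }z\}
$$
is locally bounded by the slice description, and its exponential is semialgebraic. So there is $x$ over $z$ with $\rho_{\hat U}(x)\leq C\rho_Z(z)$.

Choose $\alpha$ with $\cM(x,\alpha)\leq\varphi(z)+1$. The right-hand side is at most $e(x)+1\leq C\rho_Z(z)$. By Theorem B and \eqref{ME}, after translating $(x,\alpha)$ by $G$ we have
$$
\rho_{\hat U}(x)+\Ent(\alpha)\leq C\rho_Z(z).
$$
Let $Y$ and $\tilde\Phi$ be as in Proposition \ref{phi}, restricted over $\hat U$. By Proposition \ref{app}, there is $y\in Y$ over $z$ with
$$
\rho_Y(y)\leq C_m\rho_Z(z),\qquad\Phi(y)\leq\varphi(z)+C\ep_m\rho_Z(z)+1.
$$
On the other hand, $\Phi(y)\geq\varphi(z)$ for every $y$ over $z$. We may take $C_m$ to be an integer and $e^{\tilde\Phi}$ to be semialgebraic. Then
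$$
\Theta(z)=\inf\{\tilde\Phi(y)\,;\ y\text{ lies over }z,\ \rho_Y(y)\leq C_m\rho_Z(z)\}
$$
has a semialgebraic exponential, and $|\varphi-\Theta|\leq(C\ep_m+\ep'C_m)\rho_Z+C'$. Choose $m$ large and then $\ep'$ small. By Lemma \ref{tame}, $\varphi$ is tame on $Z$. This is hypothesis (i).

\smallskip
{\it Step 4. Positivity.} Let $T\subset\fM$ be irreducible and closed. Choose a smooth dense Zariski open subset of $T$ on which the isotropy group of the closed orbit has constant dimension and a constant number of components. Let $q(x_0)$ lie in this subset, with $x_0$ cscK. Nearby points of $T$ correspond to closed orbits in $S$ whose isotropy groups are contained in $G_0$, and are therefore equal to $G_0$. So the germ of $T$ is the isomorphic image of a smooth germ $\Delta\subset S^{G_0}$.

Let $K_0$ be a maximal compact subgroup of the identity component of $G_0$, preserving a cscK metric on $X_{x_0}$. It acts on each fibre over $\Delta$. The implicit function theorem of LeBrun--Simanca \cite{LS}, applied to $K_0$-invariant potentials, gives a smooth family of extremal metrics over $\Delta$. They are cscK, because the Futaki invariants of the fibres vanish. So $\varphi$ is smooth on $\Delta$. By \eqref{wp}, its Levi form on a tangent vector $\xi$ at $x_0$ is $\int|\dbar v|^2\MA(\alpha)$.

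Suppose that this vanishes. Then $v$ is holomorphic along $X_{x_0}$. Its horizontal lift to $\cO(1)$ for the Chern connection is also holomorphic, since $v$ is $\Omega$-orthogonal to the fibre. Thus $\xi$ is a trivial first-order deformation of $(X_{x_0},\cO(1))$, and is tangent to $Gx_0$. As $S$ is transversal to this orbit, $\xi=0$. This is hypothesis (ii).

By Theorem C, $\fM$ is a scheme and $\Lambda$ is ample. \qed

\section{Concluding remarks}

The obstruction of \cite{M1} is the character by which the center of the isotropy group acts on the Chow line. At a cscK point, this character can be nontrivial for every large level, while the identity component always acts trivially on the CM line. Theorem A shows that nothing else stands in the way. Once the Chow linearization is replaced by the CM linearization, every cscK manifold, including the example of \cite{OSY}, is a polystable point of $U$.

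It follows that, in any algebraic family of polarized manifolds, the fibres which degenerate to a cscK manifold form a Zariski open set, and the cscK fibres form a constructible set. The cscK fibres with finite automorphism group correspond to an open subset of $\fM$, and so form a Zariski open set.

The scheme $\fM$ is in general not proper. We make no claim about a compactification whose boundary has a modular meaning.

\begin{thebibliography}{99}
\bibitem{Al} J.~Alper, {\it Good moduli spaces for Artin stacks}, Ann. Inst. Fourier {\bf 63} (2013).
\bibitem{AFS} J.~Alper, M.~Fedorchuk and D.~Smyth, {\it Second flip in the Hassett--Keel program: existence of good moduli spaces}, Compos. Math. {\bf 153} (2017).
\bibitem{AHR} J.~Alper, J.~Hall and D.~Rydh, {\it A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. {\bf 191} (2020).
\bibitem{BBT} B.~Bakker, Y.~Brunebarbe and J.~Tsimerman, {\it o-minimal GAGA and a conjecture of Griffiths}, Invent. Math. {\bf 232} (2023).
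\bibitem{BB} R.~Berman and B.~Berndtsson, {\it Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics}, J. Amer. Math. Soc. {\bf 30} (2017).
\bibitem{BBEGZ} R.~Berman, S.~Boucksom, P.~Eyssidieux, V.~Guedj and A.~Zeriahi, {\it K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties}, J. Reine Angew. Math. {\bf 751} (2019).
\bibitem{BBJ} R.~Berman, S.~Boucksom and M.~Jonsson, {\it A variational approach to the Yau--Tian--Donaldson conjecture}, J. Amer. Math. Soc. {\bf 34} (2021).
\bibitem{BDL1} R.~Berman, T.~Darvas and C.~H.~Lu, {\it Convexity of the extended K-energy and the large time behavior of the weak Calabi flow}, Geom. Topol. {\bf 21} (2017).
\bibitem{BDL2} R.~Berman, T.~Darvas and C.~H.~Lu, {\it Regularity of weak minimizers of the K-energy and applications to properness and K-stability}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 53} (2020).
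\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy, {\it Real algebraic geometry}, Springer, 1998.
\bibitem{BJ} S.~Boucksom and M.~Jonsson, {\it From complex to non-Archimedean geometry: an approach to the YTD conjecture}, arXiv:2602.10800.
\bibitem{Ch} X.~X.~Chen, {\it Space of K\"ahler metrics III}, Invent. Math. {\bf 175} (2009).
\bibitem{CC} X.~X.~Chen and J.~Cheng, {\it On the constant scalar curvature K\"ahler metrics (II)}, J. Amer. Math. Soc. {\bf 34} (2021).
\bibitem{CS} X.~X.~Chen and S.~Sun, {\it Calabi flow, geodesic rays, and uniqueness of constant scalar curvature K\"ahler metrics}, Ann. of Math. {\bf 180} (2014).
\bibitem{CT} T.~Collins and V.~Tosatti, {\it K\"ahler currents and null loci}, Invent. Math. {\bf 202} (2015).
\bibitem{Da} T.~Darvas, {\it The Mabuchi geometry of finite energy classes}, Adv. Math. {\bf 285} (2015).
\bibitem{DR} T.~Darvas and Y.~Rubinstein, {\it Tian's properness conjectures and Finsler geometry of the space of K\"ahler metrics}, J. Amer. Math. Soc. {\bf 30} (2017).
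\bibitem{DX} T.~Darvas and M.~Xia, {\it The volume of pseudoeffective line bundles and partial equilibrium}, Geom. Topol. {\bf 28} (2024).
\bibitem{Dem} J.-P.~Demailly, {\it Analytic methods in algebraic geometry}, International Press, 2012.
\bibitem{Der} R.~Dervan, {\it The constant scalar curvature K\"ahler condition is very general}, preprint.
\bibitem{DN} R.~Dervan and P.~Naumann, {\it Moduli of polarised manifolds via canonical K\"ahler metrics}, arXiv:1810.02576.
\bibitem{DGL} E.~Di Nezza, V.~Guedj and C.~H.~Lu, {\it Finite entropy vs finite energy}, Comment. Math. Helv. {\bf 96} (2021).
\bibitem{Don} S.~K.~Donaldson, {\it Scalar curvature and projective embeddings, I}, J. Differential Geom. {\bf 59} (2001).
\bibitem{FS} A.~Fujiki and G.~Schumacher, {\it The moduli space of extremal compact K\"ahler manifolds and generalized Weil--Petersson metrics}, Publ. RIMS {\bf 26} (1990).
\bibitem{EGA} A.~Grothendieck, {\it \'El\'ements de g\'eom\'etrie alg\'ebrique II}, Publ. Math. IH\'ES {\bf 8} (1961).
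\bibitem{Ho} L.~H\"ormander, {\it An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.
\bibitem{K1} J.~Koll\'ar, {\it Non-quasi-projective moduli spaces}, Ann. of Math. {\bf 164} (2006).
\bibitem{K2} J.~Koll\'ar, {\it Quotients by finite equivalence relations}, in: Current developments in algebraic geometry, MSRI Publ. {\bf 59} (2012).
\bibitem{LMB} G.~Laumon and L.~Moret-Bailly, {\it Champs alg\'ebriques}, Springer, 2000.
\bibitem{LS} C.~LeBrun and S.~Simanca, {\it Extremal K\"ahler metrics and complex deformation theory}, Geom. Funct. Anal. {\bf 4} (1994).
\bibitem{LWX} C.~Li, X.~Wang and C.~Xu, {\it Quasi-projectivity of the moduli space of smooth K\"ahler--Einstein Fano manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 51} (2018).
\bibitem{M1} T.~Mabuchi, {\it An obstruction to asymptotic semistability and approximate critical metrics}, Osaka J. Math. {\bf 41} (2004).
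\bibitem{M2} T.~Mabuchi, {\it An energy-theoretic approach to the Hitchin--Kobayashi correspondence for manifolds, I}, Invent. Math. {\bf 159} (2005).
\bibitem{Mo} A.~Moriwaki, {\it The continuity of Deligne's pairing}, Internat. Math. Res. Notices (1999).
\bibitem{Ne} A.~Neeman, {\it The topology of quotient varieties}, Ann. of Math. {\bf 122} (1985).
\bibitem{OSY} H.~Ono, Y.~Sano and N.~Yotsutani, {\it An example of an asymptotically Chow unstable manifold with constant scalar curvature}, Ann. Inst. Fourier {\bf 62} (2012).
\bibitem{PRS} D.~H.~Phong, J.~Ross and J.~Sturm, {\it Deligne pairings and the Knudsen--Mumford expansion}, J. Differential Geom. {\bf 78} (2008).
\bibitem{Ro} A.~Robinson, {\it Complete theories}, North-Holland, 1956.
\bibitem{ST} G.~Schumacher and H.~Tsuji, {\it Quasi-projectivity of moduli spaces of polarized varieties}, Ann. of Math. {\bf 159} (2004).
\bibitem{Sz} G.~Sz\'ekelyhidi, {\it The K\"ahler--Ricci flow and K-polystability}, Amer. J. Math. {\bf 132} (2010).
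\bibitem{Tr} A.~Trusiani, {\it A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations}, arXiv:2605.30063.
\bibitem{Vi} E.~Viehweg, {\it Quasi-projective moduli for polarized manifolds}, Springer, 1995.
\bibitem{XZ} C.~Xu and Z.~Zhuang, {\it On positivity of the CM line bundle on K-moduli spaces}, Ann. of Math. {\bf 192} (2020).
\bibitem{ZZ} J.~Zhang and K.~Zhou, {\it On the geometry of non-collapsed polarized cscK surfaces}, arXiv:2606.02816.
\end{thebibliography}

\end{document}
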